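\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{carre}{Carr\'e du champ identity}
\newtheorem*{assumJ}{Assumptions on $J$}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\numberwithin{equation}{section}

\title[The dynamical exponent of Ising ferromagnets]{The dynamical exponent of Ising ferromagnets through a ``carr\'e du champ'' identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Glauber dynamics of ferromagnetic Ising models above the upper critical dimension. For interactions with an infinite tail, which may be arbitrarily weak and decay exponentially, we prove that the relaxation time is comparable to the susceptibility, in every finite volume and up to the critical point. This gives the predicted dynamical exponent $z=2$, where earlier work gave polynomial bounds with a non-universal exponent. The proof isolates a resonant term in the variation of the two-point function, and estimates its mass and its ``carr\'e du champ'' separately.
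\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}\label{sec:setting}

Let $M$ be an infinite finitely generated group with identity $o$ and word length $|x|$. Let $V(R)$ be the number of $x$ with $|x|\le R$. The main example is $\Z^d$ with the $\ell^1$ norm.

A \emph{kernel} is a symmetric, left-invariant, summable matrix $T=(T(x,y))_{x,y\in M}$. We put $T(x):=T(o,x)$ and call $\m(T):=\sum_xT(x)$ the \emph{mass} of $T$. Kernels act on $\ell^2(M)$, with operator norm $\|T\|$. We write $S\preceq T$ for inequality of all entries, and $S\le T$ for inequality of quadratic forms. The constants in $\lesssim$ and $\simeq$ may depend on the model, but never on the volume, the temperature or the external field.

To a kernel $T$ we attach
$$L_T:=\m(T)\Id-T,\qquad \Gamma_T(u)(x):=\frac12\sum_yT(x,y)\big(u(x)-u(y)\big)^2 .$$
Neither depends on the diagonal of $T$.

\begin{carre}
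For $u\in\ell^2(M)$ one has $L_T(u^2)=2u\,L_Tu-2\Gamma_T(u)$. Summing over $M$ gives
\begin{equation}\label{carre}
\langle Tu,u\rangle=\m(T)\|u\|_2^2-\sum_x\Gamma_T(u)(x).
\end{equation}
In particular, $0\le L_S\le L_T$ whenever $0\preceq S\preceq T$ off the diagonal.
\end{carre}

An \emph{interaction} is a kernel $I$ whose off-diagonal entries are non-negative. For a finite set $\Lambda\subset M$ and $h\in\R^\Lambda$, the Ising measure on $\{-1,1\}^\Lambda$ is
$$\nu^\Lambda_{I,h}(\sigma)\propto\exp\Big(\frac12\sum_{x,y\in\Lambda}I(x,y)\sigma_x\sigma_y+\sum_{x\in\Lambda}h_x\sigma_x\Big).$$
The diagonal of $I$ has no effect, and any boundary condition can be absorbed in $h$. We set $G^\Lambda_I(x,y):=\nu^\Lambda_{I,0}(\sigma_x\sigma_y)$. As $\Lambda$ increases to $M$, this increases to the two-point function $G_I$. The susceptibility is $\chi(I):=\sum_xG_I(o,x)$.

\begin{assumJ}
Throughout, $J\succeq0$ is a fixed kernel with $J(x)>0$ for all $x\ne o$. We write $G_\beta$ and $\chi(\beta)$ for $G_{\beta J}$ and $\chi(\beta J)$, and $\beta_c:=\sup\{\beta:\chi(\beta)<\infty\}$. Let $A_R$ be the operator of averaging over balls of radius $R$, and let
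$$\rho(R):=\sup_{\beta<\beta_c}\|A_RG_\beta\delta_o\|_2^2 .$$
Three further conditions will be invoked when needed.
\begin{itemize}
\item The bubble condition:
\begin{equation}\tag{$B$}\label{B}
\sup_{\beta<\beta_c}\sum_xG_\beta(x)^2<\infty .
\end{equation}
\item Its quantitative form, for some $\theta>0$:
\begin{equation}\tag{$B_\theta$}\label{Bt}
\rho(R)\lesssim R^{-\theta},\qquad R\ge1 .
\end{equation}
\item A lower bound on the tail, for some $a,c,C>0$:
\begin{equation}\tag{$T_a$}\label{Ta}
J(x)\ge c\exp(-C|x|^a),\qquad x\ne o .
\end{equation}
\end{itemize}
\end{assumJ}

\begin{rem}\label{rem:B}
\begin{itemize}
\item Since $u\le V(1)A_1u$ pointwise for $u\ge0$, \eqref{Bt} implies \eqref{B}.
\item Under \eqref{B}, the function $\sup_{\beta<\beta_c}G_\beta\delta_o$ is in $\ell^2$. Approximating it by finitely supported functions shows that $\rho(R)\to0$ as $R\to\infty$.
\item Condition \eqref{B} forces $\beta_c<\infty$, because $G_\beta(x)\ge\tanh(\beta J(x))$. By \cite{ABF}, $\beta_c$ is the usual critical point on $\Z^d$.
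\end{itemize}
\end{rem}

\subsection{The van Hove property}

In the heat-bath Glauber dynamics of $\nu=\nu^\Lambda_{\beta J,h}$, each spin is resampled at rate one from its conditional law. Write $\Var_x$ and $\Ent_x$ for the variance and the entropy under that law, where $\Ent_\nu F=\nu(F\log F)-\nu(F)\log\nu(F)$. Let $\tau(\Lambda,\beta,h)$ and $\kappa(\Lambda,\beta,h)$ be the best constants in
$$\Var_\nu F\le\tau\sum_{x\in\Lambda}\nu(\Var_xF),\qquad \Ent_\nu F\le\kappa\sum_{x\in\Lambda}\nu(\Ent_xF),$$
with $F>0$ in the second inequality. Thus $\tau$ is the relaxation time (the inverse spectral gap), and relative entropy decays at least like $e^{-t/\kappa}$ along the dynamics.

Linearising around $F=1$ gives $\tau\le\kappa$. Testing on linear functions of $\sigma$ gives
\begin{equation}\label{lower}
\chi_\Lambda(\beta):=\|G^\Lambda_{\beta J}\|\le\tau(\Lambda,\beta,0).
\end{equation}
The conventional theory of critical slowing down, which goes back to van Hove, predicts that \eqref{lower} has the right order above dimension four; see \cite{HH}. In terms of the correlation length $\xi$, the prediction is $\tau\simeq\xi^z$ with $z=2$. We use the following strong form of it.

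\begin{definition}
The interaction $J$ has property $(V\!H)$ if
$$\kappa(\Lambda,\beta,h)\lesssim\chi_\Lambda(\beta)$$
for all finite $\Lambda\subset M$, all $\beta\in[0,\beta_c]$ and all $h\in\R^\Lambda$.
\end{definition}

By \eqref{lower}, $(V\!H)$ implies $\tau\simeq\kappa\simeq\chi_\Lambda$ in zero field, whatever the shape of $\Lambda$. On $\Z^d$ we also put
$$\tau(\beta):=\sup_\Lambda\tau(\Lambda,\beta,0),\qquad \xi(\beta)^2:=\frac1{\chi(\beta)}\sum_x|x|^2G_\beta(x).$$

\subsection{Main result}

\begin{theorem}\label{thm:main}
Property $(V\!H)$ holds in each of the following cases.
\begin{itemize}
\item[(a)] $M=\Z^d$ and $J(x)=j\mathbf 1_{|x|=1}+j'e^{-\mu|x|^a}$, where $j\ge0$, $j',\mu>0$, $0<a\le1$ and $d>4+a$.
\item[(b)] $M=\Z^d$ and $J(x)=|x|^{-d-\alpha}$ for $x\neq0$, where $\alpha>0$ and $d>2\min(\alpha,2)$.
\item[(c)] $V(R)\simeq R^d$ and $J(x)=e^{-(|x|/N)^a}$, where $0<a\le1$, $d>4+a$ and the integer $N$ is large enough.
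\end{itemize}
If moreover $M=\Z^d$ and $\sum_x|x|^2J(x)<\infty$, then
\begin{equation}\label{z2}
\tau(\beta)\simeq\chi(\beta)\simeq\xi(\beta)^2\simeq\frac1{\beta_c-\beta},\qquad \frac{\beta_c}2\le\beta<\beta_c .
\end{equation}
\end{theorem}

No small parameter is required in (a) or (b). The theorem follows from a general criterion.

\begin{theorem}\label{thm:crit}
Let $M$ and $J$ be as in Subsection \ref{sec:setting}. The following hold uniformly in $\Lambda$, $h$ and $\beta\le\beta_c$.
\begin{itemize}
\item[(i)] Under \eqref{B}, $\kappa(\Lambda,\beta,h)\le C_\eta\,\chi_\Lambda(\beta)^{1+\eta}$ for every $\eta>0$.
\item[(ii)] Under \eqref{Bt} and \eqref{Ta} with $\theta=a$, there is $C$ such that $\kappa\lesssim\chi_\Lambda(1+\log\chi_\Lambda)^C$.
\item[(iii)] Under \eqref{Bt} and \eqref{Ta} with $\theta>a$, property $(V\!H)$ holds. If $M=\Z^d$ and $\sum_x|x|^2J(x)<\infty$, then \eqref{z2} holds too.
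\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:crit}]
We assemble the results of Section \ref{sec:main}. The bounds on $\kappa$ in Theorem \ref{thm:crit} come from Proposition \ref{prop:kappa} and \eqref{dini}. On $\Z^d$ we have $\sup_\Lambda\chi_\Lambda(\beta)=\|G_\beta\|=\chi(\beta)$, so $(V\!H)$ and \eqref{lower} give $\tau(\beta)\simeq\chi(\beta)$. The other two comparisons in \eqref{z2} are Proposition \ref{prop:xi}.

For Theorem \ref{thm:main} we check the hypotheses of (iii). In case (a), Proposition \ref{prop:RP} gives $\theta=d-4>a$. In case (b), it gives $\theta=d-2\min(\alpha,2)>0$, and \eqref{Ta} holds for every $a>0$. In case (c), Proposition \ref{prop:spread} and Lemma \ref{lem:nash} give $\theta=d(1-4/d')$, where $d'\in(4,\min(d,8))$ is fixed before $N$. This exceeds $a$ when $d'$ is close to $\min(d,8)$.
\end{proof}

\subsection{Comparison to previous results and examples}

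Sharp critical relaxation times are known on the complete graph \cite{DLP} and for hierarchical models \cite{BB}. On $\Z^2$, polynomial bounds at criticality are due to Lubetzky and Sly \cite{LS}. We are not aware of an earlier determination of $z$ for an Ising model with a summable translation-invariant interaction on $\Z^d$. The closest works, and the ideas we take from them, are the following.

\begin{itemize}
\item Bauerschmidt and Dagallier \cite{BD} bound the log-Sobolev constant of any ferromagnet in terms of its susceptibility, using the inequality of Ding, Song and Sun \cite{DSS}. For $d>4$ they obtain a power of $(\beta_c-\beta)^{-1}$, whose exponent depends on the amplitude in the mean-field bound for $\chi$. Lemma \ref{lem:loc} below is their argument in the form given by stochastic localisation \cite{Eld,EKZ,CE}, and is not new. Our contribution is to bring the exponent down to its sharp value $1$.

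\item The loss in that exponent is caused by one term in the variation of $G$, in which two high frequencies combine into a low one. Bernicot and Frey \cite{BF} met a similar \emph{resonant} term in the study of Sobolev algebras. They split it off from the paraproducts and rewrote it with the carr\'e du champ identity, so that energy estimates could replace pointwise gradient bounds. Following them, we use this identity in two static estimates. By \eqref{carre}, our resonant term is the difference of a mass term and an energy, and the energy is dominated by that of $G$ itself (Lemma \ref{lem:ric}). This identifies the correlation length, and it yields \eqref{Bt} in case (c) without Fourier analysis or reflection positivity.

\item The mass of the resonant term is small when only low frequencies of the interaction are varied. The tail of $J$ lets us do this while staying ferromagnetic. Varying the tail rather than the temperature is an idea used by Hutchcroft \cite{Hut} to obtain exact asymptotics in long-range percolation.

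\item The static estimates have many antecedents. The bound $\chi\simeq(\beta_c-\beta)^{-1}$ under \eqref{B} is due to Aizenman and Graham \cite{Aiz,AG}. On $\Z^d$, mean-field bounds on the two-point function are known for various interactions; see \cite{Sak,CS,DP}. The recent proof in \cite{DMPS} also starts from a differential inequality for $G$. We prove what we need for our interactions, and claim no novelty for those exponents on $\Z^d$.
\end{itemize}

Our argument needs $J$ to have infinite range. It does not settle the strictly nearest-neighbour model, and it does not treat periodic boundary conditions. Here are some cases that it does cover.

\begin{itemize}
\item Add $j'e^{-\mu|x|}$ to the nearest-neighbour interaction, with $j'>0$ as small and $\mu$ as large as desired. Then \eqref{z2} holds for $d\ge6$. For $d=5$, Theorem \ref{thm:crit}(ii) applies and gives $\tau(\beta)\simeq\chi(\beta)$ up to a power of $\log\chi(\beta)$.

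\item At $\beta=\beta_c$, in a box of side $n$ with any boundary condition, the relaxation time is $O(n^2)$ in case (a) and $O(n^{\min(\alpha,2)})$ in case (b); see Proposition \ref{prop:RP}. Case (b) includes the one-dimensional models with $\alpha<1/2$.

\item Case (c) includes non-commutative examples, such as the discrete Heisenberg groups of growth degree at least six.
\end{itemize}

\section{Technical preliminaries}

We first state the correlation inequalities that we use. They hold for any symmetric matrix $I$ on a finite set $\Lambda$ with non-negative off-diagonal entries, and the sites need not be distinct.

\begin{lemma}\label{lem:corr}
Write $G=G^\Lambda_I$.
\begin{itemize}
\item[(i)] \emph{(Griffiths; see \cite{FV}.)} The entries of $G$ are non-negative, and non-decreasing in $\Lambda$ and in each entry of $I$. In particular $G(x,y)\ge\tanh I(x,y)$ for $x\neq y$.
\item[(ii)] \emph{(Lebowitz \cite{Leb}, Aizenman \cite{Aiz}.)} The cumulant
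\begin{align*}
U(x,y,u,v):={}&\nu^\Lambda_{I,0}(\sigma_x\sigma_y\sigma_u\sigma_v)-G(x,y)G(u,v)\\
&-G(x,u)G(y,v)-G(x,v)G(y,u)
\end{align*}
satisfies
$$0\le-U(x,y,u,v)\le2\sum_{w\in\Lambda}G(x,w)G(y,w)G(u,w)G(v,w).$$
\item[(iii)] \emph{(FKG, and Ding--Song--Sun \cite[Corollary 1.3]{DSS}.)} For every $h\in\R^\Lambda$,
$$0\le\Cov_{\nu^\Lambda_{I,h}}(\sigma_x,\sigma_y)\le G(x,y).$$
\end{itemize}
\end{lemma}

By (iii), the covariance matrix of $\nu^\Lambda_{I,h}$ has norm at most $\|G^\Lambda_I\|$ for every $h$. For an interaction on $M$ we also have $\|G^\Lambda_I\|\le\chi(I)$, by (i) and Schur's test.

The next lemma reduces the dynamics to a static problem. It combines \cite{BD} and \cite{CE}; we give the proof since the exact constant in the exponential matters.

\begin{lemma}\label{lem:loc}
Let $(K_t)_{0\le t\le T}$ be a bounded measurable family of positive semi-definite matrices on $\Lambda$, and put $I_t:=I-\int_0^tK_u\,du$. Assume that every $I_t$ has non-negative off-diagonal entries, and that $I_T$ is diagonal. Then, for every $h$, the entropy constant $\kappa$ of $\nu=\nu^\Lambda_{I,h}$ satisfies
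$$\kappa\le\exp\Big(\int_0^T\|K_t\|\,\|G^\Lambda_{I_t}\|\,dt\Big).$$
\end{lemma}

\begin{proof}
Let $W$ be a Brownian motion in $\R^\Lambda$. Define random probability measures by $\nu_0=\nu$ and
$$d\nu_t(\sigma)=\nu_t(\sigma)\langle\sigma-b_t,K_t^{1/2}dW_t\rangle,$$
where $b_t$ is the mean of $\sigma$ under $\nu_t$. Then $\E\nu_t=\nu$. It\^o's formula for $\log\nu_t(\sigma)$ shows that $\nu_t=\nu^\Lambda_{I_t,h_t}$ for some random field $h_t$.

Fix $F>0$. Put $Q_t:=\nu_t(F)$, and let $b^F_t$ be the mean of $\sigma$ under $F\nu_t/Q_t$. Then $dQ_t=Q_t\langle b_t^F-b_t,K_t^{1/2}dW_t\rangle$. Since $\E\Ent_{\nu_t}F=\nu(F\log F)-\E[Q_t\log Q_t]$, we get
$$\frac d{dt}\E\Ent_{\nu_t}F=-\frac12\E\big[Q_t\langle b^F_t-b_t,K_t(b^F_t-b_t)\rangle\big].$$
Let $c_t:=\|G^\Lambda_{I_t}\|$. All exponential tilts of $\nu_t$ have covariance at most $c_t\Id$, so $\log\nu_t(e^{\langle v,\sigma-b_t\rangle})\le c_t\|v\|_2^2/2$ for all $v\in\R^\Lambda$. The entropy inequality gives
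$$\langle v,b^F_t-b_t\rangle\le Q_t^{-1}\Ent_{\nu_t}F+c_t\|v\|_2^2/2 .$$
Optimising in $v$ yields $Q_t\|b^F_t-b_t\|_2^2\le2c_t\Ent_{\nu_t}F$. By Gronwall's lemma,
$$\Ent_\nu F\le\exp\Big(\int_0^T\|K_t\|c_t\,dt\Big)\,\E\Ent_{\nu_T}F .$$

The measure $\nu_T$ is a product, so $\Ent_{\nu_T}F\le\sum_x\nu_T(\Ent_xF)$, where $\Ent_x$ now refers to $\nu_T$. For any positive probability measure $\pi$, the corresponding quantity $\pi(\Ent_xF)$ is the infimum of $\pi(F\log(F/f)-F+f)$ over positive functions $f$ not depending on $\sigma_x$. It is therefore concave in $\pi$. Jensen's inequality and $\E\nu_T=\nu$ finish the proof.
\end{proof}

\section{Main result}\label{sec:main}

A \emph{path} is a family $I_t=I_0+\int_0^tK_u\,du$, $0\le t\le T$, where $I_0$ is an interaction and the $K_u\succeq0$ are kernels, measurable in $u$ and of bounded mass. Along a path we write $G=G_{I_t}$, $\chi=\chi(I_t)$ and $K=K_t$, and a dot denotes the derivative in $t$. We set
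$$\eps:=(GKG)(o,o)=\langle G\delta_o,KG\delta_o\rangle .$$

\begin{lemma}[Decomposition]\label{lem:dec}
Along a path, $1/\chi$ is non-increasing, and
\begin{equation}\label{lip}
\frac1{\chi(I_s)}-\frac1{\chi(I_t)}\le\int_s^t\m(K_u)\,du,\qquad s<t .
\end{equation}
If $\chi(I_T)<\infty$, then $t\mapsto G\delta_o$ is Lipschitz and almost everywhere differentiable in $\ell^1(M)$, and
\begin{equation}\label{dec}
\dot G=GKG-E,\qquad 0\preceq E\preceq GKG,\qquad E\preceq\eps\,G^2 .
\end{equation}
\end{lemma}

\begin{proof}
In finite volume,
\begin{align*}
\dot G^\Lambda(x,y)&=\frac12\sum_{u,v\in\Lambda}K(u,v)\Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)\\
&=(G^\Lambda KG^\Lambda)(x,y)+\frac12\sum_{u,v\in\Lambda}K(u,v)U(x,y,u,v).
\end{align*}
By Lemma \ref{lem:corr}, this is non-negative. By the same lemma, the last term is non-positive and at least
$$-\sum_wG(x,w)G(w,y)\,(GKG)(w,w)=-\eps\,G^2(x,y).$$
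The largest row sum $r_\Lambda$ of $G^\Lambda$ thus satisfies $0\le\dot r_\Lambda\le\m(K)r_\Lambda^2$. Since $r_\Lambda$ increases to $\chi$, we obtain \eqref{lip}.

Suppose $\chi(I_T)<\infty$. Integrate in $t$ and let $\Lambda$ increase to $M$. Monotone convergence gives $G_{I_t}-G_{I_s}\succeq0$ and
$$\int_s^t(GKG-\eps G^2)\,du\preceq G_{I_t}-G_{I_s}\preceq\int_s^tGKG\,du .$$
Each entry is therefore Lipschitz, and \eqref{dec} holds almost everywhere with $E:=GKG-\dot G$. Finally $\dot G\delta_o$ is bounded in $\ell^1$, so $G\delta_o$ is its Bochner integral in $\ell^1$.
\end{proof}

The term $GKG$ is all that a Gaussian field would produce. The resonant term is $E$. We only have an entrywise bound on it, and \eqref{carre} is what turns this into a useful bound on quadratic forms. Put
$$e:=\frac{\m(E)}{\chi^2},\qquad Y:=\frac{L_G}{\chi^2},\qquad\text{so that}\qquad G=\chi\,(\Id-\chi Y).$$
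Note that $Y\ge0$, and that $0\le G\le\chi\Id$ because $G$ is a covariance.

\begin{lemma}\label{lem:ric}
Along a path with $\chi(I_T)<\infty$, the following hold for almost every $t$.
\begin{itemize}
\item[(i)] $\dot\chi=(\m(K)-e)\chi^2$ and $0\le e\le\min(\m(K),\eps)$.
\item[(ii)] For every $\eta>0$, the operator $Z:=(Y+\eta\Id)^{-1}$ satisfies
$$\dot Z\le\m(K)\chi^2\,\Id+2\eps\chi Z .$$
\item[(iii)] If $M=\Z^d$, then $\dot Y\le L_K+2e\chi Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows by taking masses in \eqref{dec}. For the rest, observe that
$$L_{G^2}=\chi^2\Id-G^2=2\chi L_G-L_G^2,\qquad L_{GKG}=\m(K)L_{G^2}+GL_KG .$$
The entrywise bound in \eqref{dec} and the identity \eqref{carre} give
\begin{equation}\label{res}
0\le L_E\le\eps L_{G^2}\le2\eps\chi L_G .
\end{equation}
Differentiate $Y$, using $\dot L_G=L_{GKG}-L_E$ and (i). The two terms proportional to $\m(K)\chi Y$ cancel, and we are left with
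$$\dot Y=-\m(K)\chi^2Y^2+\chi^{-2}GL_KG+2e\chi Y-\chi^{-2}L_E .$$
By \eqref{res}, $\dot Y\ge-\m(K)\chi^2Y^2-2\eps\chi Y$. Since $\dot Z=-Z\dot YZ$, $ZY^2Z\le\Id$ and $ZYZ\le Z$, this proves (ii). On $\Z^d$ all kernels commute, so $GL_KG\le\chi^2L_K$, which proves (iii).
\end{proof}

We now construct a path along which $\eps$ is small. Assume \eqref{B}. For integers $R\ge1$, put
$$w(R):=\frac{\beta_c}4\min_{0<|x|\le2R}J(x),\qquad \bar\rho(R):=\sup_{R'\ge R}\rho(R').$$
Both sequences are non-increasing and tend to $0$, and $w(R)>0$. Fix $R_0$ with $\bar\rho(R_0)\le1/2$, and let $s_0:=\min(w(R_0),1)$. For $0<s\le s_0$ define
$$R(s):=\max\{R:w(R)\ge s\},\qquad P_s:=A_{R(s)}^2,\qquad \omega(s):=\bar\rho(R(s)).$$
The kernel $P_s$ is positive semi-definite, has mass one, and has entries in $[0,1]$. The function $\omega$ is non-decreasing, at most $1/2$, and tends to $0$ as $s\to0$.

Under \eqref{Ta} we have $w(R)\ge c'\exp(-C'R^a)$, hence $R(s)\gtrsim(1+|\log s|)^{1/a}$. Together with \eqref{Bt} this gives
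\begin{equation}\label{dini}
\omega(s)\lesssim(1+|\log s|)^{-\theta/a}.
\end{equation}

\begin{proposition}\label{prop:tail}
Assume \eqref{B}, and let $\beta_c/2\le\beta<\beta_c$. For $0<s\le s_0$, the kernel
$$I^s:=\beta J-\int_0^sP_u\,du$$
satisfies $I^s\succeq\beta J/2$ off the diagonal, and
$$\chi(I^s)\le\frac{1+2\omega(s)}s .$$
\end{proposition}

\begin{proof}
Let $x\ne o$ and $k=\lceil|x|/2\rceil$. If $P_u(x)\ne0$, then $R(u)\ge k$, so $u\le w(k)$. Therefore
$$\int_0^{s_0}P_u(x)\,du\le w(k)\le\beta J(x)/2,$$
which is the first claim.

Thus $t\mapsto I^{s_0-t}$ is a path, with $\m(K)=1$, ending at $\beta J$. By Griffiths' inequality, at the point $I^u$ we have
$$\eps=\|A_{R(u)}G_{I^u}\delta_o\|_2^2\le\rho(R(u))\le\omega(u).$$
Lemma \ref{lem:ric}(i) now gives
$$\frac1{\chi(I^s)}\ge\frac1{\chi(\beta)}+\int_0^s(1-\omega(u))\,du\ge s\,(1-\omega(s)).$$
We conclude using $\omega\le1/2$.
\end{proof}

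The leading coefficient in this bound is exactly $1$. In Lemma \ref{lem:loc} that coefficient becomes the exponent of $\chi_\Lambda$.

\begin{proposition}\label{prop:kappa}
Assume \eqref{B}. For every finite $\Lambda$, every $h$ and every $\beta\le\beta_c$,
$$\kappa(\Lambda,\beta,h)\lesssim\chi_\Lambda\exp\Big(2\int_{s_1}^{s_0}\omega(s)\,\frac{ds}s\Big),$$
where $\chi_\Lambda=\chi_\Lambda(\beta)$ and $s_1:=\min(s_0,1/\chi_\Lambda)$.
\end{proposition}

\begin{proof}
Note that $\chi_\Lambda\ge1$. Suppose first that $\beta_c/2\le\beta<\beta_c$. We apply Lemma \ref{lem:loc} in two stages, with all kernels restricted to $\Lambda$.

For $0<s\le s_0$ we take $K_s=P_s$, so that $\|K_s\|\le1$. By Griffiths' inequality and Proposition \ref{prop:tail},
\begin{align*}
\int_0^{s_0}\|G^\Lambda_{I^s}\|\,ds&\le\int_0^{s_0}\min\Big(\chi_\Lambda,\frac{1+2\omega(s)}s\Big)ds\\
&\le1+\log\chi_\Lambda+2\int_{s_1}^{s_0}\omega(s)\,\frac{ds}s .
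\end{align*}

Let $I'$ be $I^{s_0}$ with its diagonal set to zero, so that $0\preceq I'\preceq\beta_cJ$. In the second stage, which lasts one unit of time, we take $K=I'+\beta_c\m(J)\Id$. This is positive semi-definite, with norm at most $2\beta_c\m(J)$. Off the diagonal, the interaction decreases linearly from $I'$ to $0$, so the susceptibility stays below $\chi(I')\le2/s_0$. This stage contributes at most $4\beta_c\m(J)/s_0$ to the exponent, and the claim follows.

For $\beta<\beta_c/2$ we use the second stage alone, with $\beta J$ in place of $I'$ and the bound $\chi(\beta_c/2)<\infty$. The case $\beta=\beta_c$ follows by letting $\beta\uparrow\beta_c$ with $\Lambda$, $h$ and the test function fixed.
\end{proof}

The exponential factor is $O(\chi_\Lambda^\eta)$ for every $\eta>0$, because $\omega(s)\to0$. By \eqref{dini}, it is bounded by a power of $1+\log\chi_\Lambda$ if $\theta=a$, and by a constant if $\theta>a$.

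To read off the exponent $z$, we have to compare $\chi$ with $\xi$. We use the same path, now with the energy part of Lemma \ref{lem:ric}.

\begin{proposition}\label{prop:xi}
Let $M=\Z^d$, and assume \eqref{Bt} and \eqref{Ta} with $\theta>a$. Put $D(p):=\sum_xJ(x)(1-\cos p\cdot x)$. For $\beta_c/2\le\beta<\beta_c$ and $p\in[-\pi,\pi]^d$,
\begin{equation}\label{OZ}
\chi(\beta)\simeq\frac1{\beta_c-\beta},\qquad \chi(\beta)-\widehat G_\beta(p)\simeq\frac{\chi(\beta)^2D(p)}{1+\chi(\beta)D(p)} .
\end{equation}
If $\sum_x|x|^2J(x)<\infty$, then $\xi(\beta)^2\simeq\chi(\beta)$.
\end{proposition}

\begin{proof}
By \eqref{lip}, $1/\chi(\beta)$ is Lipschitz and vanishes at $\beta_c$. Hence $1/\chi(\beta)\le\m(J)(\beta_c-\beta)$.

For the converse, let $\beta<\beta'<\beta_c$, $K=A_{R_0}^2$ and $j_0=\min_{0<|x|\le2R_0}J(x)$. The interaction $I=\beta'J-j_0(\beta'-\beta)K$ dominates $\beta J$ off the diagonal. Along the straight path from $I$ to $\beta'J$ in the direction $K$, we have $\eps\le1/2$. Lemma \ref{lem:ric}(i) gives
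$$\frac1{\chi(\beta)}\ge\frac1{\chi(I)}\ge\frac{j_0(\beta'-\beta)}2 ,$$
and we let $\beta'\uparrow\beta_c$.

For the second estimate, we identify $Y$ with its Fourier multiplier $Y(p)$. Follow the straight path from $0$ to $I'$, as in the previous proof, and then the path $t\mapsto I^{s_0-t}$. On the first part, $e$ and $\chi$ are bounded by constants. On the second part, $e\le\eps$, and by \eqref{dini},
\begin{equation}\label{sum}
\int\eps\chi\,dt\le2\int_0^{s_0}\omega(s)\,\frac{ds}s<\infty .
\end{equation}
Initially $Y=0$, and the operators $L_K$ integrate to $\beta L_J$. Lemma \ref{lem:ric}(iii) and Gronwall's lemma therefore give $Y(p)\lesssim D(p)$ at the endpoint $\beta J$. Also $Y(p)\le1/\chi$, because $G\ge0$. This is the upper bound in \eqref{OZ}.

At the start of the second part we have $\chi\le2/s_0$, and $G(x)\ge\tanh(\beta J(x)/2)\gtrsim J(x)$ for $x\neq0$. By \eqref{carre}, $Y(p)\gtrsim D(p)$ there. Along the second part $\chi^2\le2\dot\chi$, so $\int\chi^2dt\le2\chi(\beta)$. Apply Lemma \ref{lem:ric}(ii) and \eqref{sum}, and let $\eta\to0$. For $p\neq0$ we obtain, at the endpoint,
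$$\frac1{Y(p)}\lesssim\frac1{D(p)}+\chi(\beta).$$
This is the lower bound.

Finally, divide the second estimate in \eqref{OZ} by $|p|^2$, and let $p\to0$ along each coordinate axis. If $J$ has a finite second moment, this gives $\sum_x|x|^2G_\beta(x)\simeq\chi(\beta)^2$.
\end{proof}

It remains to verify \eqref{Bt}. On $\Z^d$, the nearest-neighbour interaction, the interactions $e^{-\mu|x|}$, and their positive mixtures are reflection positive. For such $J$ one has the infrared bound
\begin{equation}\label{IR}
\widehat G_\beta(p)\lesssim\frac1{\beta D(p)},\qquad \beta<\beta_c,\quad p\ne0;
\end{equation}
see \cite{FILS,Bis}. The interactions in cases (a) and (b) are of this form, since $r\mapsto e^{-\mu r^a}$ with $a\le1$ and $r\mapsto r^{-d-\alpha}$ are completely monotone.

\begin{proposition}\label{prop:RP}
Let $J$ be as in case (a) or (b) of Theorem \ref{thm:main}. Put $b=2$ in case (a) and $b=\min(\alpha,2)$ in case (b), and assume only that $d>2b$. Then \eqref{Bt} holds with $\theta=d-2b$. Moreover $\chi_\Lambda(\beta_c)\lesssim n^b$ if $\Lambda$ is contained in a box of side $n$.
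\end{proposition}

\begin{proof}
In both cases $D(p)\gtrsim|p|^b$. Since $G_\beta$ increases with $\beta$, we may assume that $\beta$ is bounded away from $0$. We have $|\widehat A_R|\le1$ and $\|A_R\delta_o\|_2^2=1/V(R)$. By \eqref{IR} and Plancherel's theorem,
$$\|A_RG_\beta\delta_o\|_2^2\lesssim\int_{|p|\le1/R}\frac{dp}{|p|^{2b}}+\frac{R^{2b}}{V(R)}\lesssim R^{2b-d}.$$
Similarly, for $u\ge0$ supported in $\Lambda$ and $\beta<\beta_c$,
$$\langle G^\Lambda_{\beta J}u,u\rangle\le\langle G_\beta u,u\rangle\lesssim\|u\|_1^2\int_{|p|\le1/n}\frac{dp}{|p|^b}+n^b\|u\|_2^2\lesssim n^b\|u\|_2^2 .$$
Let $\beta\uparrow\beta_c$.
\end{proof}

Without reflection positivity, Lemma \ref{lem:ric}(ii) takes the place of \eqref{IR}. The only geometric input is a Nash inequality with a small constant.

\begin{proposition}\label{prop:spread}
Let $d>4$, $4<d'<\min(d,8)$ and $r_0\ge1$. There is $\delta_0>0$, depending only on $d,d',r_0$, with the following property. Suppose that $\m(J)=1$, that $\sup_xJ(x)\le\delta\le\delta_0$, and that
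\begin{equation}\tag{$N$}\label{N}
\|u\|_2^2\le r\langle L_Ju,u\rangle+\delta r^{-d/2}\|u\|_1^2,\qquad r\ge r_0,\quad u\in\ell^1(M).
\end{equation}
Then $\rho(R)\lesssim V(R)^{-(1-4/d')}$.
\end{proposition}

\begin{proof}
Choose $\vartheta\in(0,1/10)$ so small that, with $\gamma:=2\vartheta/(1-\vartheta)$,
$$(1-\gamma)d\ge d',\qquad 4\sqrt{5\vartheta}<2-d'/4 .$$
In this proof, $C$ depends only on $d,d',r_0$. We use the path $\beta\mapsto\beta J$, so $K=J$. At $\beta=0$ we have $\chi=1$ and $\eps=J(o)\le\delta$, and $\eps$ is continuous on $[0,\beta_c)$.

Suppose that $\eps\le\vartheta$ on an interval $[0,\beta^*]$ with $\beta^*<\beta_c$. We will show that $\eps\le C\delta$ there. For small $\delta_0$, continuity then shows that $\eps\le\vartheta$, and hence all the estimates below, hold on $[0,\beta_c)$. On $[0,\beta^*]$ we have $(1-\vartheta)\chi^2\le\dot\chi\le\chi^2$, so we can use $\chi$ as the time variable.

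\smallskip
\emph{Step 1: comparison with a resolvent.} At $\beta=1/2$, \eqref{lip} gives $\chi\le2$, and $G(x)\ge\tanh(J(x)/2)\ge J(x)/4$ for $x\ne o$. By \eqref{carre}, $Y\ge L_J/16$ at that point. For $1/2\le\beta\le\beta^*$, Lemma \ref{lem:ric}(ii) gives
$$\frac{dZ}{d\chi}\le\frac{\Id}{1-\vartheta}+\frac\gamma\chi Z .$$
Since $(1-\vartheta)(1-\gamma)=1-3\vartheta$, integration yields
$$Z\le\chi^\gamma\Big(\frac{L_J}{16}+\eta\Id\Big)^{-1}+\frac{\chi}{1-3\vartheta}\Id .$$
Inversion reverses the order of positive operators. Letting $\eta\to0$, we get
$$Y\ge L_J\Big(16\chi^\gamma\Id+\frac{\chi L_J}{1-3\vartheta}\Big)^{-1}.$$
As $G=\chi(\Id-\chi Y)$, it follows that
\begin{equation}\label{resolv}
\frac G\chi\le3\vartheta\,\Id+(\Id+\ell L_J)^{-1},\qquad \ell:=\frac{\chi^{1-\gamma}}{16}.
\end{equation}

\smallskip
\emph{Step 2: smoothing by $G$.} Fix $\chi_*>2$, depending only on $\vartheta$ and $r_0$, such that $\vartheta\ell\ge r_0$ when $\chi\ge\chi_*$. In that range $\beta>1/2$.

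Let $f\in\ell^1$, $u=(\Id+\ell L_J)^{-1}f$ and $q=\langle u,f\rangle$. Then $\|u\|_1\le\|f\|_1$ and $\ell\langle L_Ju,u\rangle\le q$. By \eqref{N} with $r=\vartheta\ell$,
$$q^2\le\|f\|_2^2\|u\|_2^2\le\|f\|_2^2\big(\vartheta q+\delta(\vartheta\ell)^{-d/2}\|f\|_1^2\big).$$
Hence $q\le2\vartheta\|f\|_2^2+C\delta\ell^{-d/2}\|f\|_1^2$. Combining this with \eqref{resolv} and $\|Gf\|_2^2\le\chi\langle Gf,f\rangle$, we obtain
\begin{equation}\label{smooth}
\|Gf\|_2\le\chi\Big(\sqrt{5\vartheta}\,\|f\|_2+C\sqrt\delta\,\chi^{-d'/4}\|f\|_1\Big),\qquad\chi\ge\chi_* .
\end{equation}

\smallskip
\emph{Step 3: the derivative of $G$.} Put $v:=GJG\delta_o$. Then $\|v\|_1=\chi^2$, and $\|v\|_2\le\sqrt\delta$ at $\beta=0$. By \eqref{dec}, we have pointwise
$$0\le\dot G\delta_o\le v,\qquad 0\le\dot v\le2GJv .$$
While $\chi\le\chi_*$, the bound $\|GJv\|_2\le\chi\|v\|_2$ and Gronwall's lemma give $\|v\|_2\le\chi_*^4\sqrt\delta$. For $\chi\ge\chi_*$, we apply \eqref{smooth} with $f=Jv$ and find
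$$\frac d{d\chi}\|v\|_2\le\frac{4\sqrt{5\vartheta}}\chi\|v\|_2+C\sqrt\delta\,\chi^{1-d'/4}.$$
By the choice of $\vartheta$, it follows that
\begin{equation}\label{v}
\|v\|_2\le C\sqrt\delta\,\chi^{2-d'/4}\qquad\text{on }[0,\beta^*].
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Put $g:=G\delta_o$. Since $d\beta\le2\chi^{-2}d\chi$ and $d'>4$, \eqref{v} gives
$$\|g-\delta_o\|_2\le C\sqrt\delta\int_1^\infty\chi^{-d'/4}\,d\chi\le C\sqrt\delta .$$
Therefore
$$\eps=\langle g,Jg\rangle\le\delta+2\sqrt\delta\,\|g-\delta_o\|_2+\|g-\delta_o\|_2^2\le C\delta,$$
as required.

Finally, $A_R$ is a contraction on $\ell^2$, and $\|A_Rf\|_2\le V(R)^{-1/2}\|f\|_1$. Applying both bounds to $\dot G\delta_o$, we get for every $\beta<\beta_c$
\begin{align*}
\|A_Rg\|_2&\lesssim V(R)^{-1/2}+\int_1^\infty\min\big(V(R)^{-1/2},\chi^{-d'/4}\big)\,d\chi\\
&\lesssim V(R)^{-1/2+2/d'}.\qedhere
\end{align*}
\end{proof}

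Multiplying $J$ by a constant only rescales $\beta$, so in case (c) we may normalise $\m(J)=1$. The last lemma is the usual pseudo-Poincar\'e argument on groups \cite{CSC}, applied at scale $N$.

\begin{lemma}\label{lem:nash}
Let $V(R)\simeq R^d$, and let $J(x)=c_Ne^{-(|x|/N)^a}$ have mass one. Then $\sup_xJ(x)\le\delta$ and \eqref{N} hold with $\delta=CN^{-d}$, where $C$ and $r_0$ do not depend on $N$.
\end{lemma}

\begin{proof}
Constants here are independent of $N$. Volume growth gives $c_N\simeq N^{-d}$, so $J\lesssim N^{-d}$ everywhere and $J(x)\gtrsim N^{-d}$ for $|x|\le2N$.

Put $\Delta(y):=\|u-u(\cdot\,y)\|_2$. Then $\Delta(yz)\le\Delta(y)+\Delta(z)$, and by \eqref{carre},
$$\langle L_Ju,u\rangle=\frac12\sum_yJ(y)\Delta(y)^2 .$$
For $|y|\le N$, average the inequality $\Delta(y)^2\le2\Delta(z)^2+2\Delta(z^{-1}y)^2$ over $|z|\le N$. This gives $\Delta(y)^2\lesssim\langle L_Ju,u\rangle$.

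Let $k\ge1$ be an integer. Every element of length at most $kN$ is a product of $k$ elements of length at most $N$. Hence $\|u-A_{kN}u\|_2^2\lesssim k^2\langle L_Ju,u\rangle$, and for some $r_0\ge1$,
$$\|u\|_2^2\le r_0k^2\langle L_Ju,u\rangle+C(kN)^{-d}\|u\|_1^2 .$$
For $r\ge r_0$, the choice $k=\lfloor(r/r_0)^{1/2}\rfloor$ gives \eqref{N}.
\end{proof}

\end{document}
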